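# Log-concave sampling with $\kappa^{1/2+o(1)}d^{o(1)}$ gradient queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a strongly log-concave, log-smooth distribution on $\mathbb R^d$ with condition number $\kappa$ can be sampled to total variation error $\varepsilon$, without a warm start, using $\sqrt\kappa\,(\kappa d/\varepsilon)^{o(1)}$ gradient queries. This attains the optimal exponents of $\kappa$ and of $d$ simultaneously.

## 1. The result

Let $V\in C^2(\mathbb R^d)$ satisfy $\alpha I\preceq\nabla^2V\preceq\beta I$. Put $\kappa=\beta/\alpha$ and $\mu\propto e^{-V}$.

**Theorem 1.** For every $\eta>0$ there are a constant $C_\eta$ and a randomized algorithm with the following property. Given $\alpha,\beta$, an accuracy $\varepsilon\in(0,1/2)$, and a point $x_0$ with $|\nabla V(x_0)|\le\sqrt{\beta d}$, it makes at most
$$C_\eta\,\sqrt\kappa\,(\kappa d/\varepsilon)^\eta$$
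queries to $\nabla V$ on every execution. The law of its output is within total variation distance $\varepsilon$ of $\mu$.

Accelerated gradient descent finds such an $x_0$ in $\sqrt\kappa$ times a logarithm many queries. The best previous bounds are as follows, where $\widetilde O$ hides logarithms.

| Queries | Setting | Source |
|---|---|---|
| $\widetilde O(\kappa^{1/2}d^{1/4})$ | warm start | Chen–Chewi–Lu–Zhang [1]; Yuan–Guo–Chen [2] |
| $\widetilde O(\kappa^{1/2}d)$ | cold start | Lu–Luo, as reported in [8] |
| $\widetilde O(\kappa^{2/3}d^{1/3})$ | cold start | Chen–Chewi–Rakhlin–Zhang [3] |
| $\widetilde O(\kappa^{6/7}d^{1/4})$ | cold start | Yuan–Guo–Chen [2] |
| $\widetilde O(\kappa d^{1/5})$ | cold start | Chen–Chewi–Lu–Zhang [4] |
| $d^{o(1)}$ | $\kappa=2$, $\varepsilon=1/10$ | OpenAI [5] |
| $\kappa\,(\kappa d/\varepsilon)^{o(1)}$ | cold start | Guo et al. [6] |

So full acceleration previously cost a power of $d$, even from a warm start, and subpolynomial dependence on $d$ cost a full factor $\kappa$.

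Already for Gaussians, $\Omega(\sqrt\kappa)$ queries are necessary when $\kappa\ge4$, $d\ge\sqrt\kappa$ and $\varepsilon\le1/16$ (Zhou–Suzuki [7], building on [9]). This gives:

**Corollary 2.** If $\sqrt\kappa\le d\le\kappa^{O(1)}$ and $\kappa^{-O(1)}\le\varepsilon\le1/16$, the query complexity of strongly log-concave sampling is $\kappa^{1/2+o(1)}$.

The subpolynomial factor in Theorem 1 cannot be made polylogarithmic, because $\exp(\Omega(\log^{1/3}d))$ queries are needed at $\kappa=2$ [8]. Our dependence on $1/\varepsilon$ is subpolynomial, whereas it is polylogarithmic in [1–4]. The constants are very large, and we make no optimality claim for $d<\sqrt\kappa$.

**Plan.** High-order integrators are accurate near equilibrium, but a cold start is far from equilibrium, and accelerated dynamics do not contract errors. We separate the difficulties into three statements.

1. Given one sample, a further *independent* sample costs about $\sqrt\kappa$ queries (Section 5). That chain only has to be implemented at equilibrium.
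2. A few cold samples and many such resamples give a smoothed gradient with small Gaussian noise (Section 6).
3. With this oracle, Hamiltonian dynamics can be run from a cold start, because its integration error is bounded by its own entropy dissipation (Section 7).

If $T(R)$ is the cost at condition number $R^2$, these give $T(nR)\lesssim n\,T(R)+n^9R$, up to subpolynomial factors. Iterating proves the theorem.

**Credits.** The transport, the Appell polynomial estimate and the centering flow in Sections 2–3 follow ideas of [5]. We prove the forms needed here, including a positivity property that is essential for acceleration. The reflection chain comes from [1, 2]. Second variations of the Wasserstein distance were used for entropic acceleration in [10, 11]. We also use the ideas of stochastic localization [13], higher-order Stein kernels [14] and randomized multilevel estimation [15].

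## 2. Tools

### 2.1 Conventions

Throughout, $D$ is a large parameter and $\eta>0$ is a small constant. All dimensions, scales, inverse scales and values $|\nabla V(0)|$ are $D^{O(1)}$. A quantity is *negligible* if it can be made $O(D^{-A})$ for any prescribed constant $A$. Algorithms and constants may depend on $\eta$, $A$ and other fixed orders. In an exponent, $O(\eta)$ hides an absolute constant.

A routine called at a point $a$ also incurs an error $O(D^{-A}|a|)$, from truncating fixed-point iterations and from one numerical differentiation. We do not display this error, since all points at which routines are called have polynomially bounded second moments.

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|X\|=(\mathbb E|X|^2)^{1/2}$. The standard Gaussian law is $\gamma$, and $Z$ always denotes a fresh sample from it. The Gaussian divergence $\nabla^*F=z\cdot F-\operatorname{div}F$ satisfies $\|\nabla^*F\|\le\|F\|+\|\nabla F\|$ under $\gamma$. We use Talagrand's inequality $W_2^2(\rho,q)\le\frac2\alpha\mathrm{KL}(\rho\|q)$ for $\alpha$-strongly log-concave $q$.

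### 2.2 Gaussian smoothing

Let $V$ be convex with bounded Hessian. For $0\le t'<t$, put
$$U_t=-\log\big(e^{-V}*N(0,tI)\big),\qquad g_t=\nabla U_t,\qquad q_a^{t,t'}(x)\propto e^{-U_{t'}(x)-\frac{|x-a|^2}{2(t-t')}},\qquad q^t_a=q_a^{t,0}.$$
For Brownian motion $Y$ started from $e^{-V}$, the law $q_a^{t,t'}$ is that of $Y_{t'}$ given $Y_t=a$. Hence these kernels compose, and a Brownian bridge turns a sample of $q_a^t$ into one of $q_a^{t,t'}$. We use three standard facts.

**(F1)** For $X\sim q_a^t$, we have $g_t(a)=\mathbb E\nabla V(X)=(a-\mathbb EX)/t$. Also $\frac{\alpha}{1+\alpha t}I\preceq\nabla g_t\preceq\min(\beta,1/t)I$.

**(F2)** There is a coupling of $X\sim q_a^t$ and $\bar X\sim q^t_{\bar a}$ with
$$|X-\bar X|\le|a-\bar a|,\qquad \|X-\bar X-(a-\bar a)\|\le t\|\nabla V(X)-\nabla V(\bar X)\|.$$
Take the stationary synchronous coupling of the two Langevin diffusions. The second bound follows because $\mathbb E|X-\bar X-(a-\bar a)|^2$ has time derivative zero.

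**(F3)** Suppose $\alpha I\preceq\nabla^2U\preceq I$ and $G=\nabla U(x)-\nabla U(\bar x)$. By co-coercivity, every vector $\Delta$ satisfies
$$\langle\Delta,G\rangle\ge\tfrac14|G|^2+\tfrac\alpha4|\Delta|^2-2|x-\bar x-\Delta|^2.$$

For a tensor $T$ of order at least two, let $|T|_*$ be the largest Frobenius norm obtained by inserting a unit vector into one slot. If $S\cdot T$ denotes contraction of one slot of $S$ with one slot of $T$, then
$$|S\cdot T|_*\le|S|_*|T|_*,\qquad |S\cdot T|\le|S|_*|T|.\tag{1}$$
Also $|T|\le\sqrt d\,|T|_*$ if some slot has dimension $d$. The chain rule uses only such contractions. Therefore $|\cdot|_*$-bounds on derivatives pass to compositions and, by Gronwall's inequality, to flows.

**Lemma 3.** For $k\ge1$, we have $|\nabla^kg_t|_*\le C_k\min(\beta,1/t)\,t^{(1-k)/2}$.

*Proof.* Let $X\sim q_a^t$ and $A_k(x)=\nabla_\theta^k\big[e^{\theta\cdot x}/\mathbb Ee^{\theta\cdot X}\big]_{\theta=0}$. For any tensor $S$, the derivatives of $\langle S,A_k\rangle$ of order below $k$ are centered, and the $k$-th derivative is $k!\,\mathrm{Sym}\,S$. Applying Poincaré's inequality $k$ times gives $\|\langle S,A_k(X)\rangle\|\le k!\,t^{k/2}|S|$.

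Thus for 1-Lipschitz $f$, the tensor $\nabla_a^k\mathbb Ef(X)=t^{-k}\mathbb E[(f-\mathbb Ef)A_k]$ has norm at most $k!\,t^{(1-k)/2}$. Apply this to both formulas in (F1), and use the symmetry of $\nabla^kg_t$. ∎

### 2.3 A transport that is nearly polynomial in its parameters

Fix $(t,a)$. For $v\in\mathbb R^2$ with $|v|^2<t$ and $w=(w^1,w^2)\in(\mathbb R^d)^2$, write $v\cdot w=v_1w^1+v_2w^2$. Define
$$\nu_v(dw)=f_v(w)\gamma(dw),\qquad f_v(w)=\exp\big(U_t(a)-U_{t-|v|^2}(a+v\cdot w)\big).$$
Along a path $v(\cdot)$, solve
$$\dot W^i=-\dot v_i\,G,\qquad G=g_{t-|v|^2}(a+v\cdot W).\tag{2}$$
The heat equation gives $\partial_{v_i}f_v=-\nabla^*_{w^i}(f_vG)$. Hence (2) transports $\nu_v$ along the path. Note that $\nu_0=\gamma$, and that $a+v\cdot W\sim q_a^{t,t-|v|^2}$ under $\nu_v$.

**Lemma 4.** Fix $k$ and $m$, and let $b\le1/4$. Start (2) at $z\sim\gamma$ and follow a polygonal path from $0$ through $m$ vertices with coordinates in $[-b\sqrt t,b\sqrt t]$. Then the final value of $G$ is within $C_{k,m}b^k\sqrt{d/t}$, in $L^2(\gamma)$ and uniformly in the vertices, of a polynomial in the vertices. This polynomial has degree at most $C_{k,m}$ and coefficients in $L^2(\gamma)$.

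*Proof.* Rescale to $t=1$. Put $T_j=(\nabla^jg_{1-|v|^2})(a+v\cdot W)$, so that $T_0=G$, and put $M=\nabla_zW$. Differentiating $\partial_tU=\frac12\Delta U-\frac12|\nabla U|^2$ gives
$$\dot T_j=\sum_i\dot v_i\big[T_{j+1}\cdot(W^i+v_iG)-v_i\,\Delta\nabla^jg\big]+(v\cdot\dot v)Q_j .$$
Here $Q_j$ is a sum of contractions $T_l\cdot T_{j+1-l}$ with $1\le l\le j$. The bracket is the adjoint of $\nabla_{w^i}$ in $L^2(\nu_v)$ applied to $T_{j+1}$. Since $z\mapsto W$ pushes $\gamma$ to $\nu_v$, this becomes
$$\dot T_j=\nabla_z^*\big(M^{-1}(\dot v\otimes T_{j+1})\big)+(v\cdot\dot v)Q_j.\tag{3}$$
We also have $\dot M=-(\dot vv^\top\otimes T_1)M$.

Call $T_j$ ($j\ge1$), $\nabla_z^lM$ ($l\ge0$) and $M^{-1}$ the generators. Let $\mathcal A$ consist of the sums of iterated single-slot contractions of their blocks, with coefficients polynomial in $v$. Then:

- $\mathcal A$ is closed under $\nabla_z$.
- Each element of $\mathcal A$ has bounded $|\cdot|_*$, by Lemma 3, (1) and Gronwall's inequality.
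- The derivative along the path of a generator, or of $G$, is linear in $\dot v$ with coefficients in $\mathcal A+\nabla^*\mathcal A$.

Say that a quantity is *$k$-good* if it is within $O(b^k\sqrt d)$ of a polynomial of bounded degree in the vertices. Every element of $\mathcal A$ is 0-good. Suppose all are $k$-good.

Let $\mathcal I$ be Lagrange interpolation in the vertices, of large fixed degree. It is bounded and commutes with $\nabla_z$ and $\nabla^*$. For $F\in\mathcal A$, both $F-\mathcal IF$ and its gradient are $O(b^k\sqrt d)$, so $\nabla^*F$ is $k$-good. Integrating along the path, whose length is $O(b)$, shows that the generators and $G$ are $(k+1)$-good. This passes to all of $\mathcal A$ by (1) and the identity
$$S\cdot T-\mathcal IS\cdot\mathcal IT=(S-\mathcal IS)\cdot T+\mathcal IS\cdot(T-\mathcal IT).\qquad∎$$

For $v=(s,0)$ we drop the second component and write $\nu_s,W_s,G_s$. Then $\partial_sW_s=-G_s$ and $G_0=g_t(a)$. Moreover,
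$$\nu_s=\mathrm{Law}\big(s(X-a)/t+\sqrt{1-s^2/t}\,Z\big),\qquad X\sim q_a^t.\tag{4}$$
Thus $\frac12W_s+\frac{\sqrt3}2Z\sim\nu_{s/2}$, and
$$a+\tfrac s4W_s+\tfrac{\sqrt3\,s}4Z\sim q_a^{t,\,t-s^2/4}.\tag{5}$$

### 2.4 Computing with Gaussian noise

An *$(\iota,\Gamma,\delta)$-simulator* of $g_t$ is a randomized map $S$ such that, for every $a$, the law of $S(a+\iota Z)$ is within $W_2$-distance $\delta$ of $N(g_t(a),\Gamma^2I)$. We also require $S$ to be $O(1)$-Lipschitz from inputs to laws in $W_2$. The simulator is not told $a$.

An *exact $(\iota,\Gamma)$-simulator* has negligible error in total variation and need not be Lipschitz. Adding Gaussian noise to the output turns a negligible $W_2$ error into a negligible total variation error.

We will often *top up* a Gaussian noise of known covariance to a larger prescribed covariance. In particular, one may decrease $\iota$ or increase $\Gamma$. Also, one copy of $a+\iota Z$ yields $m$ independent copies with noise $\iota\sqrt m$: add the vectors $\iota\sqrt m\,(Z_l-\bar Z)$.

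A *system* is an equation
$$x_i=b_i+\sum_{j\le m}B_{ij}\,g_{t_j}(x_j),\qquad i\le m,$$
where $B$ is a scalar matrix with $\|B\|_{\rm op}\max_j\mathrm{Lip}(g_{t_j})\le1/2$. It has a unique solution, whose entries we call its nodes. Any tuple satisfying the system up to negligible error is negligibly close to this solution.

**Lemma 5.** Suppose each $g_{t_i}$ has an $(\iota,\Gamma,\delta)$-simulator, and $\|B\|_{\rm op}(1+\Gamma/\iota)=o(1)$. Given $b$ with Gaussian noise of size at most $\iota/(3\log D)$, one can produce a vector within $W_2$-distance $O(\sqrt m\,\delta)$ of
$$N\big((g_{t_i}(x_i))_{i\le m},\,\Gamma^2I\big).$$
The procedure is $O(1)$-Lipschitz and makes $O(m\log^2D)$ simulator calls. With exact simulators, its error is negligible in total variation.

*Proof.* Split the input into $\lceil\log^2D\rceil$ independent copies $b^{(l)}$, each with noise at most $\iota/2$. Start from $u=0$. In round $l$, top up the noise in $b^{(l)}+Bu$ to covariance $\iota^2I$, and apply the simulators to get the next $u$.

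With perfect simulators, $u$ is Gaussian and its mean follows the fixed-point iteration. The $W_2$ errors obey $e_{l+1}\le\sqrt m\,\delta+e_l/2$, and the Lipschitz constants obey an analogous recursion. Total variation errors add. ∎

Our main example is the *transport system* on $[-s,s]$, where $s/\sqrt t$ is polynomially small. Given $W_{u_0}$, write $W_u=W_{u_0}-\int_{u_0}^uG$ and replace $G$ by its interpolant at $O(1)$ Gauss–Legendre points $s_l$. This gives a system with $\|B\|_{\rm op}=O(s^2)$. If $W_{u_0}\sim\nu_{u_0}$, Lemma 4 shows that its nodes are negligibly close to $a+s_lW_{s_l}$.

## 3. Simulation by convex combinations of gradients

Call a simulator *barycentric* if it is a function of its input and of independent Gaussian seeds, and has the form
$$S=\Gamma N+\sum_l\omega_l\nabla V(X_l),$$
subject to three conditions:

- $N$ is a standard Gaussian linear function of the seeds.
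- The weights $\omega_l$ are fixed, positive and sum to one.
- Each $X_l$ is $O(1)$-Lipschitz in the input for fixed seeds, and its law is within $W_2$-distance $\delta$ of $q_a^t$.

**Proposition 6.** Let $0\preceq\nabla^2V\preceq I$ and $t\le D^{-2\eta}$. Then $g_t$ has a barycentric simulator with $\iota=D^{-\eta}\sqrt t$, $\Gamma=D^{2\eta}\sqrt t$ and negligible error, using $O(D^\eta)$ queries.

*Proof.* Let $r\asymp D^{-\vartheta}$, with $1/r$ an integer. We prove the following claim by induction on $j$. There is $c_j$ such that, for all small $\vartheta$ and all $t\le D^{-2\eta}$, there is a barycentric simulator of cost $O(r^{-c_j})$ with
$$\iota=r^{c_j}\sqrt t,\qquad\Gamma=r^{-c_j}D^\eta\sqrt t,\qquad\delta=O(D^{-j\eta}\sqrt{dt}).$$
Taking $j$ large and then $\vartheta$ small proves the proposition.

For $j=0$ and input $b$, let $X$ minimize $V+|\cdot-b|^2/2t$, computed by fixed-point iteration. Return $\Gamma N+\nabla V(X)$. Both $X$ and a sample of $q_a^t$ lie within $O(\sqrt{dt})$ of the mode of $q_a^t$ in $L^2$, which proves the claim.

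Assume the claim for $j$. Write $c=c_j$ and call its simulators *inner*. We reduce simulation at level $t$ to simulation at level $t'=r^2t$.

*A centering flow.* Put $\sigma=r^2\sqrt t$, $n=r^{-4}-r^{-2}$ and $t_i=t-i\sigma^2$, so that $t_n=t'$. Take independent standard Gaussians $z_1,\dots,z_n,N$. Define $Y_0=a$ and $Y_i=Y_{i-1}+\sigma W_\sigma$, using the transport at $(t_{i-1},Y_{i-1})$ started from $z_i$. Then $Y_n\sim q_a^{t,t'}$.

For that transport, set $\Theta_i=\int_0^\sigma M_s^{-1}T_1\,ds$. By (3),
$$\nabla_{z_i}^*\Theta_i=g_{t_i}(Y_i)-g_{t_{i-1}}(Y_{i-1}).$$
With $\lambda^{-1}=r^{-2c-9}D^\eta\sqrt t$, consider the flow
$$\dot z_i=-\lambda\Theta_iN,\qquad\dot N=\lambda\big(g_{t'}(Y_n)-g_t(a)\big).\tag{6}$$
Its vector field is smooth, grows at most linearly, and has zero Gaussian divergence. It therefore preserves $\gamma$, and
$$\lambda^{-1}N(0)+\int_0^1g_{t'}(Y_n(\tau))\,d\tau=g_t(a)+\lambda^{-1}N(1).\tag{7}$$
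The right side is exactly Gaussian with mean $g_t(a)$.

*Smoothness in time.* View the $i$-th transport as a function of $(Y_{i-1}/\sigma,z_i)$. By Lemma 3, all derivatives of $W_\sigma-z_i$ are $O(\sigma^2)$ in $|\cdot|_*$, and $\Theta_i$ and its derivatives are $O(\sigma)$. Since $n\sigma^2\le1$, the discrete Gronwall inequality gives $|\nabla^k\Theta_i|_*\le C_k\sigma n^{k/2}$ as a function of all the seeds.

The generator of (6) is $\lambda\mathcal L$, where
$$\mathcal LF=\sum_i\nabla^*_{z_i}(\Theta_i\nabla_NF)-\nabla_N^*(\Theta_i^\top\nabla_{z_i}F).$$
By (1), if $\|\nabla^lF\|\le C_lK_0\,n^{l/2}$ for all $l\ge1$, then $\|\nabla^l\mathcal LF\|\le C_l'\sigma n^2K_0\,n^{l/2}$ for all $l\ge0$. So the $k$-th time derivatives of $z_i$ and $N$ have $L^2$ norm $O((\lambda\sigma n^2)^k\sqrt d)=O(r^k\sqrt d)$. Interpolating the right sides of (6) at $O(1)$ Gauss–Legendre times $\tau_l$ thus has negligible error.

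*Reduction to a system.* Run (2) at $(t_{i-1},Y_{i-1})$, starting from $(z_i,N)$, along
$$0\to(\sigma,0)\to(\sigma,u)\to(0,u).$$
Up to $O(u^2)$, the last leg inverts the one-dimensional transport at the base point $Y_{i-1}+uN$. By variation of constants, the final $W^1$ therefore has derivative $\Theta_iN$ at $u=0$.

By Lemma 4, $W^1$ is negligibly close to its interpolant in $u\in[-\sigma,\sigma]$. Its second $u$-derivative is polynomially bounded, so the derivatives at $0$ are also negligibly close. Quadrature along the legs now expresses $\Theta_iN$ through $O(1)$ values of $G$, with $O(1)$ coefficients. This holds at every time $\tau$, because (6) is stationary.

Together these interpolations form a system with $m=O(r^{-4})$ nodes, which include the points $Y_n(\tau_l)$. Its coefficients are $O(\sigma\lambda+\sigma^2)$, so
$$\|B\|_{\rm op}=O(r^{2c+7}D^{-\eta}).$$
The constant term for each node $Y_n(\tau_l)$ is $a+\sigma\sum_iz_i(0)$.

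*The new simulator.* Suppose $S'$ is a barycentric simulator at level $t'$ with input noise $r^{c+5}\sqrt{t'}$. Given $a+r^{c+5}\sqrt t\,Z$, proceed as follows.

1. Split the input into two independent copies. Top up the first to $a+\sigma z_1(0)$, which defines $z_1(0)$. Draw $z_2(0),\dots,z_n(0),N(0)$.
2. Every constant term of the system is now a known vector plus an $O(1)$ multiple of $a$. Apply Lemma 5 with the second copy and the inner simulators. These allow input noise $r^{c+2}\sqrt t$ and output noise $r^{-c}D^\eta\sqrt t$ at all levels involved.
3. The constant terms for the nodes $Y_n(\tau_l)$ are known exactly. So we obtain these nodes with Gaussian noise $O(r^{c+7}\sqrt t)$. Top it up and apply $S'$ to each, obtaining $S_l'$.
4. Return $\lambda^{-1}N(0)+\sum_l\omega_lS_l'$, with the positive Gauss–Legendre weights $\omega_l$.

By (7), and because the kernels $q$ compose, this is a barycentric simulator at level $t$. Its noise, error and cost satisfy
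$$\Gamma\le\lambda^{-1}+\Gamma',\qquad\delta\le\delta'+O(D^{-(j+1)\eta}\sqrt{dt}),\qquad Q\le CQ'+O(r^{-c-5}).$$
Choose a constant $k$ with $r^k\le D^{-(j+1)\eta}$. Apply the construction $k$ times, starting from the $j=0$ simulator at level $r^{2k}t$. This proves the claim with $c_{j+1}=2c+10$. ∎

The proposition recovers the well-conditioned case of [5, 6].

**Corollary 7.** If $\kappa=O(1)$, then $\mu$ can be sampled with negligible total variation error using $D^{O(\eta)}$ queries.

*Proof.* Take $\beta=1$ and $t=D^{-4\eta}$. The proximal sampler $x\mapsto q^t_{x+\sqrt tZ}$ contracts relative entropy by $(1+\alpha t)^{-2}$ per step [12]. So it suffices to sample $q^t_a$.

Use (5) with $s=D^{-\eta}\sqrt t$, computing $W_s$ by Lemma 5 and Proposition 6. The noise of this computation is absorbed in the Gaussian term of (5). After $O(D^{2\eta}\log D)$ repetitions, the level $t$ is negligible. At that level, the Gaussian of covariance $tI$ centered at the mode has relative entropy $O(t^2d)$ with respect to the remaining conditional law. ∎

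## 4. Two lemmas on entropy decay

Let $\mu$ be $\alpha$-strongly log-concave and let $\log^{-3}D\le\theta\le1$. A kernel is a *$\theta$-step for $\mu$* with error $\zeta$ if it maps each law $\rho$ to a law $\rho'$ satisfying
$$\mathrm{KL}(\rho'\|\mu)+\theta\alpha W_2^2(\rho',\mu)\le(1+D^{-\eta})\,\mathrm{KL}(\rho\|\mu)+\zeta.\tag{8}$$
The error may depend on $\rho$.

Put $\alpha_i=2^i\alpha$ and $\mu_{i,u}(x)\propto\mu(x)e^{u\cdot x-(\alpha_i-\alpha)|x|^2/2}$. A *sweep* of length $m=O(\log D)$ starts with $u_0=0$. For $i=0,\dots,m-1$, it applies a $\theta$-step for $\mu_{i,u_i}$ to the current point $x$, and then sets $u_{i+1}=u_i+\alpha_ix+\sqrt{\alpha_i}Z$. It ends with a fresh sample of $\mu_{m,u_m}$.

**Lemma 8.** A sweep maps relative entropy $H$ with respect to $\mu$ to at most $(1-\theta/2)H+2\sum_i\mathbb E\zeta_i$.

*Proof.* Compare with the model in which $x\sim\mu$ never moves. In that model, the posterior of $x$ given $u_0,\dots,u_i$ is $\mu_{i,u_i}$. Let $B_i$ be the mean relative entropy of $x$ given $u_0,\dots,u_i$, before step $i$. Let $I_i$ be that of $u_{i+1}$.

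By the chain rule, the mean relative entropy of $x$ after step $i$ is $I_i+B_{i+1}$. Gaussian smoothing gives $I_i\le\frac{\alpha_i}2\mathbb EW_2^2$, where the distance is measured after the step. Hence
$$B_{i+1}+(1+2\theta)I_i\le(1+D^{-\eta})B_i+\mathbb E\zeta_i.$$
The output has relative entropy at most $\sum_iI_i\le e^{\theta/4}\big(H+\sum_i\mathbb E\zeta_i\big)/(1+2\theta)$. ∎

We will build $\theta$-steps from chains with a position and a momentum. At step $k$, write $H_k=H_k^y+H_k^p$ for the relative entropy, split into its position part and its conditional momentum part. Let $w_k$ be the $W_2$ distance of the position from equilibrium. Let $K$ be an independent time with $\Pr(K=k)=\lambda(1-\lambda)^k$ for $k\ge0$, where $\lambda=h\sqrt\alpha\le1/2$ and $\alpha\le1$. Any sequence $f_k$ then satisfies
$$\mathbb E(f_{K+1}-f_K)=\tfrac\lambda{1-\lambda}(\mathbb Ef_K-f_0).\tag{9}$$

**Lemma 9.** Suppose that $c_0=0$, that $c_k\ge-Ch\big(w_k\sqrt{H_k^p}+H_k^p\big)$, and that
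$$c_{k+1}-c_k\le-\tfrac18h^2\alpha w_k^2+Ch^2(H_k^p+H_{k+1}^p)+\zeta_k.\tag{10}$$
Then $\alpha\,\mathbb Ew_K^2\le C\big(\mathbb EH_K^p+h^{-2}\mathbb E\zeta_K\big)$.

*Proof.* Average (10) over $K$. Bound the left side from below using (9), and note that $\mathbb EH^p_{K+1}\le2\mathbb EH_K^p$. Then absorb the term $Ch^2\sqrt\alpha\,w_K\sqrt{H_K^p}$ by Young's inequality. ∎

## 5. From one sample to many

**Proposition 10.** There is an algorithm using $\sqrt\kappa\,D^{O(\eta)}$ queries that maps $x_0\sim\mu$ to a point $x_1$, such that the law of $(x_0,x_1)$ is negligibly close to $\mu\otimes\mu$ in total variation.

Iterating this algorithm gives polynomially many samples that are jointly negligibly close to independent.

*Proof.* Take $\beta=1$, $t=D^{-4\eta}$ and $h=D^{-3\eta}$. Write $\nu_{s,y}$ for $\nu_s$ at the base point $(t,y)$. Its mean is $-s\,g_t(y)$.

*A half-turn.* Given $y$, we map $p\sim\nu_{-h,y}$ to $p'\sim\nu_{h,y}$. The key point is to use part of $p$ itself as the simulator's noise.

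Draw $y-2hP\sim q_{y-hp}^{t-h^2,\,t-4h^2}$ by Corollary 7. By the Brownian bridge formula,
$$p=\tfrac12P+\tfrac{\sqrt3}2N,\qquad P\sim\nu_{-2h,y},$$
where $N$ is standard Gaussian and independent of $P$.

Apply Lemma 5 and Proposition 6 to the transport system from $-2h$ to $2h$, started at $P$. Let $S_l$ be the outputs of the last round and $N_l$ their Gaussian parts. Let $\omega_l$ be the positive quadrature weights, normalized to sum to one. Draw the seeds of that round, together with one further standard Gaussian $N_*$, conditionally on
$$-2h\Gamma\sum_l\omega_lN_l+c_*N_*=\tfrac{\sqrt3}2N.$$
Here $c_*\asymp1$ is chosen to match the variances. Unconditionally, the seeds are still standard Gaussian and independent of $P$. Return
$$p'=\tfrac12P-2h\sum_l\omega_lS_l+c_*N_*.$$

By (4), the law of $p'$ is negligibly close to $\nu_{h,y}$ in $W_2$. It is also negligibly close in total variation, thanks to $N_*$. Moreover, $p'-p$ equals $-2h$ times a convex combination of gradients of $V$.

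Correct $p'$ by a maximal coupling, and correct the gradient arguments by optimal couplings. Since $\nu_{h,y}$ has Gaussian tails, these corrections are negligible in $L^2$. We obtain an *ideal* kernel with
$$p'=p-2h\sum_l\omega'_l\nabla V(X_l)+e,\qquad \omega_l'>0,\quad\sum_l\omega_l'=1.\tag{11}$$
When $p\sim\nu_{-h,y}$, we have exactly $p'\sim\nu_{h,y}$ and $X_l\sim q_y^t$. In that case $\|e\|$ is negligible, and the ideal and implemented kernels agree except with negligible probability.

*A $\theta$-step.* Given $x$, put $y_0=x+\sqrt tZ$ and draw $p_0\sim\nu_{-h,y_0}$. Iterate the ideal half-turn followed by the reflection
$$y_{k+1}=y_k+2hp_k',\qquad p_{k+1}=p_k'.$$
Output a sample of $q^t_{y_K}$. The chain preserves the law proportional to $e^{-U_t(y)}\nu_{-h,y}(p)$, because at equilibrium $p'$ is standard Gaussian and independent of $y+hp'$. In particular, $H_k\le H_0$.

We verify Lemma 9 for an arbitrary initial law, with $c_k=(w_k^2-w_{k-1}^2)/2$ for $k\ge1$. Fix $k$ and drop the index. Let $\bar y$ be the image of $y$ under the optimal transport to equilibrium, and put $\Delta=y-\bar y$. Given $y$, couple $X\sim q_y^t$ and $\bar X\sim q^t_{\bar y}$ as in (F2). Put $S=\|\nabla V(X)-\nabla V(\bar X)\|$.

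By data processing and Talagrand's inequality, each $X_l$ can be coupled to $X$, given $y$, with $\|X_l-X\|^2\le2tH^p$. Then (F2) and (F3) give
$$\mathbb E\langle\Delta,\nabla V(X_l)-g_t(\bar y)\rangle\ge\tfrac1{10}S^2+\tfrac\alpha4w^2-CH^p.\tag{12}$$
The same bound holds with $g_t(y)$ in place of $\nabla V(X_l)$, and then without the last term.

By (4), (F2) and Talagrand's inequality, we can couple $p'$ to some $\bar p'\sim\nu_{h,\bar y}$, and $p$ to some $\bar p\sim\nu_{-h,\bar y}$, each at squared cost $C(H^p+h^2S^2)$. Both $\bar y+2h\bar p'$ and $\bar y-2h\bar p$ have the equilibrium law. Using them as competitors for $w_{k+1}$ and $w_{k-1}$ gives
$$c_{k+1}\le2h\,\mathbb E\langle\Delta,p'+hg_t(\bar y)\rangle+Ch^2(H^p+h^2S^2),$$
$$-c_k\le-2h\,\mathbb E\langle\Delta,p-hg_t(\bar y)\rangle+Ch^2(H^p+h^2S^2).$$

Add these, and apply (11) and (12). This step uses the positivity of the weights. The result is (10) with $\zeta_k=C\|e\|^2/\alpha$. For $k=0$ we have $H^p=0$, and the first inequality alone gives (10). The second inequality gives the required lower bound on $c_k$, because $\|\mathbb E[p\mid y]-hg_t(y)\|^2\le2H^p$.

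Lemma 9 now shows, for a constant $\theta>0$,
$$\mathbb EH_K^y+\theta\alpha\,\mathbb Ew_K^2\le H_0+D^{O(1)}\,\mathbb E\|e_K\|^2.$$
By convexity, data processing and (F2), the kernel is a $\theta$-step.

*Decorrelation.* First apply one proximal sampler step to $x_0$. The conditional relative entropy given $x_0$ then has mean at most $d/(\alpha t)$. Next apply $O(\log D)$ sweeps, stopping each when $\alpha_m\ge\beta$ so that Corollary 7 supplies the final sample. All targets $\mu_{i,u}$ have condition number at most $\kappa$.

Apply Lemma 8 to the ideal process, conditionally on $x_0$. After averaging over $x_0$, every half-turn is called at equilibrium. Hence the errors $\zeta_i$ have negligible mean, and the mutual information between $x_0$ and the output is negligible. For the same reason, the implemented process agrees with the ideal one except with negligible probability.

Finally, truncate each $K$ at $O(\lambda^{-1}\log D)$. This gives the query bound. ∎

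## 6. Smoothed gradients with small noise

In Sections 6 and 7, $V$ is convex with $\nabla^2V\preceq O(R^2)I$ and $R\ge1$. We count two kinds of operation.

- A *draw* is an exact sample from a potential in dimension $O(d)$, with condition number $O(R^2)$, whose gradient costs $O(1)$ queries. For example, a sample of $q_a^t$ with $t\asymp1$ is a draw.
- A *redraw* is a further independent sample from a law already drawn from.

**Proposition 11.** For $\sigma\le D^{-3\eta}$, the function $g_1$ has an exact $(\sigma,D^{4\eta}\sigma)$-simulator using $O(D^\eta)$ draws and $O(D^{6\eta}\sigma^{-4})$ redraws.

*Proof.* **Step 1: an exact $(D^{-\eta},D^\eta)$-simulator using polylogarithmically many draws.** All constructions here apply at any level $t\asymp1$, by scaling.

Let $r=D^{-\vartheta}$. We construct $(\iota_j,1/\iota_j,\delta_j)$-simulators with
$$\iota_j\asymp r^{6j},\qquad\delta_0=O(\sqrt d),\qquad\delta_{j+1}=O(\iota_j^2\delta_j).$$
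Then $\delta_J=O(r^{6J(J-1)}\sqrt d)$, so it suffices to take $J$ large and $\vartheta=\eta/(7J)$.

For $j=0$ and input $b$, return $b-X$ plus noise, where $X\sim q_b^1$. For the induction, put $s=r^4\iota_j$ and $\lambda=r^5\iota_j$. Let $S'$ be a simulator with input noise $\asymp r^6\iota_j$, output noise $\Gamma'$ and error $\delta'$. We improve it using $O(1)$ noisy copies of $a$.

First compute (5) by Lemma 5 with the $j$-th simulators, and complete it by one draw. This produces a point $X$ whose law is within $O(s^2\delta_j)$ of $q_a^1$. By (4), we may take
$$W_\lambda=\lambda(X-a)+\sqrt{1-\lambda^2}\,Z.$$
Along the transport through this point, $W_0$ is standard Gaussian, and
$$g_1(a)-\frac{W_0}\lambda=-\frac{W_\lambda}\lambda+\Big(G_0-\frac1\lambda\int_0^\lambda G_u\,du\Big).$$
By Lemma 4, the bracket is negligibly close to $\sum_lc_lG_{s_l}$, with interpolation points $s_l\in[-s,s]$ and $\sum_l|c_l|=O(\lambda/s)=O(r)$.

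Lemma 5 with the $j$-th simulators computes the nodes $a+s_lW_{s_l}$. It adds noise only of size $O(s^2/\iota_j)=O(r^8\iota_j)$, so we can evaluate each $G_{s_l}$ by $S'$. The resulting simulator needs input noise smaller by a constant factor, and it satisfies
$$\Gamma\le2/\lambda+Cr\Gamma',\qquad\delta\le Cr\delta'+Cs^2\delta_j.$$
Starting from the $j=0$ simulator and repeating a constant number of times completes the induction.

The same construction samples $q^1_a$ with negligible total variation error, given $a+O(D^{-3\eta})Z$.

**Step 2: noise $O(\sigma)$ at a known point $a$.** Let $X_i\sim q_a^1$ be independent, with mean $m=a-g_1(a)$, and put $\xi_i=X_i-m$. Let $\tau=\sigma D^{-3\eta}$. Fix a large $k$, and set $M=\lceil C(\sigma\tau)^{-2}\rceil$.

We choose coefficients $c_i(u)$ for $i\le k+M$ and $u\in[0,1]$. For $i>k$, put $c_i(u)=u/(\sigma M)$. For $i\le k$, start from $c_i(0)=i\tau$, and move these coefficients so that
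$$\sum_ic_i(u)^l\ \text{ is constant in }u,\qquad l=2,\dots,k+1.$$
For large $C$, the inverse function theorem makes this possible with $\dot c_i=O(\tau)$, since the Jacobian is of Vandermonde type.

We claim that the law of $Z+\sum_ic_i(u)\xi_i$ changes negligibly with $u$. By Poincaré's inequality and the Riesz theorem, every centered tensor function $T(\xi)$ has a companion $T'$ with $\|T'\|\le\|T\|$ and $\mathbb E\langle T,F\rangle=\mathbb E\langle T',\nabla F\rangle$ for all $F\in H^1$. Put $T_0=\xi$ and $T_l=(T_{l-1}-\mathbb ET_{l-1})'$.

If $|\psi|\le1$ and $\phi=\psi*\gamma$, then $|\nabla^l\phi|\le\sqrt{l!}$. Repeated integration by parts gives
$$\frac d{du}\mathbb E\phi\Big(\sum_ic_i\xi_i\Big)=\sum_i\dot c_i\Big[\sum_{l=1}^kc_i^l\,\langle\mathbb ET_l,\mathbb E\nabla^{l+1}\phi\rangle+O(\tau^{k+1}\sqrt d)\Big].$$
The main terms cancel, and the remainder is negligible. This proves the claim.

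Let $\tilde X=\sum_{i\le k}iX_i/(\sum_{i\le k}i^2)^{1/2}$. It is 1-strongly log-concave, so its law is $\tilde q_0^1$ for a convex potential $\tilde V$. For $t\in[1/2,1]$, a sample of $\tilde q_y^t$ is the projection of a draw in $\mathbb R^{kd}$. So Step 1 applies to $\tilde V$.

By the claim and (4), a rescaling of $Z+\sum_ic_i(1)X_i$ is negligibly close in law to
$$O=c\,m+\tilde W_\lambda,\qquad\tilde W_\lambda\sim\tilde\nu_\lambda,$$
with known scalars $c\asymp1/\sigma$ and $\lambda\asymp\tau$. Transporting back to $0$ gives
$$O+\int_0^\lambda\tilde G_u\,du=c\,m+\tilde W_0,\qquad\tilde W_0\sim\gamma.$$
The transport system contains the unknown $m$ only with coefficient $O(\lambda c)=O(D^{-3\eta})$. So the estimate of $m$ from Step 1 is precise enough for Lemma 5. The integral is then computed with Gaussian noise $O(\lambda D^\eta)\le1$. Dividing by $c$ gives $m$, and hence $g_1(a)$, with Gaussian noise $O(\sigma)$.

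**Step 3: an unknown point $a$.** From $a+\sigma Z$, make three independent copies. Use the first to sample $X\sim q_a^1$. With $u=2\sigma$, use the second to form the known point
$$Y=(1-u^2)a+u^2X+u\sqrt{1-u^2}\,Z=a+uW_u.$$
Interpolate on $[-s,s]$ with $s=D^{-2\eta}$. By Lemma 4, up to negligible error,
$$g_1(a)=G_0=g_{1-u^2}(Y)+\sum_lc_lG_{s_l},\qquad\sum_l|c_l|=O(\sigma/s).$$
Step 2 evaluates the first term.

The transport system through $W_u=(Y-a)/u$ contains $a$ with coefficient $O(s/\sigma)$. The third copy therefore gives its constant terms with noise $O(s)$. Lemma 5 and Step 1 evaluate the sum with noise $O(D^{3\eta}\sigma)$. ∎

## 7. Acceleration from a cold start

**Proposition 12.** Let $n\ge1$ and $n^{-2}I\preceq\nabla^2V\preceq O(R^2)I$. Then $\mu$ can be sampled with negligible total variation error using $nD^{O(\eta)}$ draws and $n^9D^{O(\eta)}$ redraws.

It suffices to construct a $\theta$-step within this budget, with $\theta\asymp\log^{-2}D$ and negligible error. Indeed, start from a Gaussian of relative entropy $D^{O(1)}$ and run $O(\log^3D)$ sweeps. End each sweep with a draw once $\alpha_m\ge1$, and apply Lemma 8.

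Fix one of the targets in a sweep. Write $U=U_1$ and $g=g_1$ for its smoothed potential and gradient. Let $\alpha$ now denote half of its strong convexity constant, so that $\alpha I\preceq\nabla^2U\preceq I$. Set
$$h=D^{-3\eta},\qquad L=\frac1{h\sqrt\alpha},\qquad\ell=h^5,\qquad 2^J\asymp L/h.$$

### 7.1 The chain

The state is $z=(y,P^1,P^2)$, with equilibrium $\pi\propto e^{-U}\otimes\gamma\otimes\gamma$. Put $p=(P^1+P^2)/\sqrt2$ and $\xi=(P^1-P^2)/\sqrt2$.

A *reset* draws $\tilde z=z+\Sigma^{1/2}Z$ and then a new state $z^+$ from the posterior $\pi(\cdot\mid\tilde z)$. Here $\Sigma=\operatorname{diag}(h^2,L^{-2},h^2)$ in the coordinates $(y,p,\xi)$. A reset costs one draw, and it barely changes $p$.

A *cycle* has two legs, each of duration $h$. In leg $i$, we follow
$$\dot y=P^i,\qquad\dot P^i=-g(y).$$
Resets occur at the end of each leg, and at the times of a Poisson clock of rate $1/h$. They cut the cycle into *segments*. On each segment, the flow is replaced by the integrator below.

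Given $x$, start from $y=x+Z$ with Gaussian momenta, and apply one reset. Run $K$ cycles, with $K$ as in Section 4, and output a sample of $q_y^1$.

*The integrator.* Divide a segment into cells of length $\ell$, truncating the last one. At level $j$, split each cell into $2^j$ equal parts. Fix a large constant $M$.

On a part $I$, let $\mathcal If$ interpolate $f$ at $M+1$ independent points, each uniform in one of $M+1$ separated windows of length comparable to $|I|$. Let $u_*$ be uniform on $I$. Replace the measure $f\,du$ by
$$\mathcal If\,du+|I|\,(f-\mathcal If)(u_*)\,\delta_{u_*}.$$
This replacement is unbiased. The total variation of its error has second moment at most $C|I|$ times the squared $L^2(I)$-distance of $f$ from polynomials of degree $M$.

Make this replacement, independently on each part, in
$$y_s=y_0+sP_0-\int_0^s(s-u)g(y_u)\,du,\qquad P_s=P_0-\int_0^sg(y_u)\,du.$$
This gives a system with $O(2^jh/\ell)$ nodes and $\|B\|_{\rm op}=O(h^2)$, and an approximate endpoint $z^{(j)}$.

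Let $\mathcal E(z_0)$ be the squared $L^2$-distance of $u\mapsto g(y_u)$ from cellwise polynomials of degree $M$, along the exact flow up to the end of the leg. The quadrature errors on the exact path are independent and centered. Stability of the system therefore gives mean squared endpoint error at most $C2^{-j}\ell\,\mathcal E(z_0)$.

With independent variables $\chi_j\sim\mathrm{Bernoulli}(2^{-j})$, the integrator returns
$$\hat z=z^{(0)}+\sum_{j=1}^J2^j\chi_j\,(z^{(j)}-z^{(j-1)}).$$
Let $e=(e_y,e_P)$ be its error, and let $\bar e$ be the mean of $e$ over the integrator's randomness. With $\mathcal E=\mathbb E\,\mathcal E(z_0)$, we obtain
$$\|e\|^2+2^J\|\bar e\|^2\le CJ\ell\,\mathcal E.\tag{13}$$

*Implementation and cost.* The reset needs $\hat z$ only up to Gaussian noise of size $1/L$. Lemma 5 and Proposition 11 provide this, with $\sigma=hD^{-5\eta}L^{-2}$.

Except with negligible probability, level $j$ is used $(1+2^{-j}L)\log^{O(1)}D$ times. So there are $LD^{O(\eta)}$ simulator calls in total. Since $L=O(n/h)$, this is within the stated budget.

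*Convention for the analysis.* All laws below are conditional on the clock. If a cycle exceeds $\log^2D$ segments, we pretend that it ends at once with an exact sample of $\pi$. This event has superpolynomially small probability and is independent of earlier cycles, so the output law changes negligibly.

### 7.2 Dissipation bounds the integration error

Consider a segment in which $P^1$ is active. Let $H$ be the relative entropy at its start, and let $h'$ be the time left in the leg. For a possible duration $s\le h'$, let $z=(y,P^1,P^2)$ be the exact endpoint. Define
$$z^\circ=(y,P^1,P^2+e_P),\qquad\tilde z=\hat z+\Sigma^{1/2}Z,$$
$$\mathcal D_s=\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(z^\circ\mid\tilde z)\,\big\|\,\pi(\cdot\mid\tilde z)\big).$$
Let $\bar{\mathcal D}$ be the mean of $\mathcal D_s$ over the duration. Let $H^+$ be the relative entropy after the reset.

**Lemma 13.** Up to negligible multiples of $1+H$,
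$$\|e\|^2+2^J\|\bar e\|^2\le h^3\bar{\mathcal D}\quad\text{for every }s,\qquad\mathbb EH^+\le(1+2^{-J})H-\tfrac12\bar{\mathcal D}.$$

*Proof.* **Entropy balance.** The exact flow preserves relative entropy. The error $e_P$ does not depend on $P^2$, so for fixed integrator randomness the map $z\mapsto z^\circ$ preserves volume. It increases relative entropy on average by
$$\mathbb E\langle P^2,\bar e_P\rangle+\tfrac12\|e_P\|^2\le\sqrt{2H}\,\|\bar e\|+\tfrac12\|e\|^2.$$
The points $z^\circ$ and $\hat z$ have the same $p$. They differ only in $y$ and $\xi$, where the reset noise has size $h$. Applying the chain rule to $(z^\circ,\tilde z)$ in both orders gives
$$H^+\le H-\mathcal D_s+Ch^{-2}\|e\|^2+\sqrt{2H}\,\|\bar e\|.$$
So the second assertion follows from the first.

**Reverse Poincaré inequality.** Just after a reset, the pair $(y_0,P^1_0)$ is a random vector plus an independent term $\frac h2Z$. Suppose that $F$ is a function of this pair with $|\nabla^kF|_*\le C_k$ for all $k\ge1$. The Hermite expansion in $Z$ gives
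$$(h/2)^2\|\nabla F\|^2\le k\|F\|^2+(h/2)^{2k}\|\nabla^kF\|^2.$$
Hence
$$\|\nabla F\|\le Ch^{-1}\|F\|+\text{negligible}.\tag{14}$$

Fix a cell $I$. Let $b^m_s$ be $g(y_s)$ minus its $L^2(I)$-projection onto polynomials in $s$ of degree at most $m$. Put
$$a_m^2=\int_I\|b_s^m\|^2\,ds=\int_I\mathbb E\langle g(y_s),b^m_s\rangle\,ds.$$
By Lemma 3, inequality (14) applies to $b_s^m$.

**Approximate integration by parts.** Regard $b=b_s^m$ as a function of $(y,P^1)$ at time $s$. It is $O(1)$-Lipschitz. Given $(\tilde y,P^1)$, the law of $y$ has mean relative entropy at most $\mathcal D_s$ with respect to the law with potential $\varphi=U+|\cdot-\tilde y|^2/2h^2$.

Push this conditional law forward by $y\mapsto y-\epsilon b$, where $\epsilon=ch^2$. The new relative entropy is nonnegative, so
$$0\le\mathcal D_s-\epsilon\,\mathbb E\big[\langle\nabla\varphi,b\rangle-\operatorname{div}_yb\big]+\epsilon^2\big(h^{-2}\|b\|^2+\|\nabla_yb\|^2\big).$$
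Here $\nabla\varphi=g(y)-(e_y+hZ)/h^2$. Using (14) and taking $c$ small, we get, up to negligible terms,
$$\mathbb E\langle g(y_s),b\rangle\le\mathbb E\operatorname{div}_yb+\tfrac14\|b\|^2+C\big(h^{-2}\mathcal D_s+h^{-4}\|e\|^2\big).\tag{15}$$

**Symplectic cancellation.** The flow preserves Poisson brackets. Therefore
$$\operatorname{div}_yb_s^m=\sum_{i\le d}\big\{(b_s^m)_i,(P_s^1)_i\big\},$$
where the brackets are computed in the initial variables. As a function of $s$, the gradient $\nabla b_s^m$ is orthogonal to polynomials of degree at most $m$. Modulo such a polynomial, $P_s^1=-\int_{\min I}^sb_u^{m-1}du$. By Cauchy–Schwarz and (14),
$$\int_I\mathbb E\operatorname{div}_yb_s^m\,ds\le C\ell h^{-2}a_ma_{m-1}+\text{negligible}.$$

Integrating (15) over $I$ now gives
$$a_m^2\le Ch^6a_{m-1}^2+C\int_I\big(h^{-2}\mathcal D_s+h^{-4}\|e\|^2\big)ds+\text{negligible}.$$
We have $a_0^2\le C(d+H)$, since $g$ is 1-Lipschitz and $\|P^1_s\|^2\le C(d+H)$. Iterate the inequality up to $m=M$ and sum over the cells.

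By (13), the terms containing $\|e\|^2$ total $O(Jh^2\mathcal E)$ and can be absorbed. The duration has density at least $1/(3h)$ on $[0,h')$. Hence, up to negligible terms,
$$\mathcal E\le Ch^{-2}\int_0^{h'}\mathcal D_s\,ds\le Ch^{-1}\bar{\mathcal D}.$$
Now (13) proves the first assertion. ∎

Let $\mathcal D^{(k)}$ be the total dissipation in cycle $k$. Sum Lemma 13 over the at most $\log^2D$ segments of a cycle, and apply (9) with $\lambda=1/L$. This gives
$$(1-Ch\log^2D)\,\mathbb EH_K+\tfrac L4\,\mathbb E\mathcal D^{(K)}\le H_0+\text{negligible}.\tag{16}$$

### 7.3 The second variation

We verify Lemma 9 with
$$c_k=h\,\mathbb E\langle\Delta_k,P_k^1+P_k^2\rangle,\qquad\Delta_k=y_k-T_k(y_k),$$
where $T_k$ is the optimal transport map to equilibrium. Clearly $c_0=0$ and $|c_k|\le2hw_k\sqrt{H_k^p}$.

*Resets as small jumps.* Only the laws matter here. By Talagrand's inequality, we may couple each $z^+$ to $z^\circ$, given $\tilde z$, so that
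$$\|\Sigma^{-1/2}(z^+-z^\circ)\|^2\le2\mathcal D_s.$$
The process then follows the exact flow, with jumps $\delta z$ at the resets. These satisfy
$$\|\delta z\|^2\le C(h^2\mathcal D_s+\|e\|^2),\qquad\|\delta p-e_P/\sqrt2\|^2\le2\mathcal D_s/L^2.\tag{17}$$

Consider one cycle, with primes marking its end, and put $\mathcal J=(\sum\|\delta z\|)^2$. Integrating the motion forward and backward gives
$$y'=y+h(P^1+P^2)-\int g(y_s)\,m^+(ds)+E^+,$$
$$y=y'-h(P'^1+P'^2)-\int g(y_s)\,m^-(ds)-E^-.$$
The density of $m^+$ is the time left in the current leg, and the density of $m^-$ is the time elapsed in it. Both are positive measures of mass $h^2$. The jump terms satisfy
$$\|E^\pm\|^2\le C\mathcal J,\qquad E^+-E^-=\sqrt2\,h\sum\delta p.$$

*Forward comparison.* Start a comparison path $\bar y_s$ at $T(y)$. Give it Gaussian momenta that are independent of $y$ and coupled to $(P^1,P^2)$ at squared cost at most $2H^p$. Let it follow the two legs without resets, so that it stays at equilibrium. Put
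$$S^2=\int\|g(y_s)-g(\bar y_s)\|^2\,m^+(ds),\qquad\varpi=\sup_s\|y_s-\bar y_s-\Delta\|.$$
The equations of motion give $\varpi^2\le C(h^2H^p+h^2S^2+\mathcal J)$. Expanding the square and applying (F3),
$$\tfrac12\|y'-\bar y_{2h}\|^2\le\tfrac12w^2+c_k+\mathbb E\langle\Delta,E^+\rangle-\tfrac14h^2\alpha w^2-\tfrac14S^2+C\varpi^2.\tag{18}$$

We use Caffarelli's theorem in the following form [16]. If $\nabla^2F\preceq bI$ and $\nabla^2F'\succeq aI$, then the optimal map from $e^{-F}$ to $e^{-F'}$ is $\sqrt{b/a}$-Lipschitz.

The law of $y'$ is a mixture of laws whose potentials have Hessian at most $2h^{-2}I$. Its own potential therefore satisfies the same upper bound, and $T'$ is $\sqrt2L$-Lipschitz. Optimal transport duality and co-coercivity of $T'$ then give
$$\tfrac12\|y'-\bar y_{2h}\|^2\ge\tfrac12w'^2+\frac{r_*^2}{3L},\qquad r_*=\|T'(y')-\bar y_{2h}\|.\tag{19}$$

*Backward comparison.* The argument for (18), run backward from $T'(y')$, gives
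$$\tfrac12w^2\le\tfrac12w'^2-c_{k+1}-\mathbb E\langle\Delta',E^-\rangle+C(h^2H'^p+\mathcal J).\tag{20}$$

*Combining.* Add (18), (19) and (20). Since $\|\Delta-\Delta'\|\le\varpi+r_*$, the jump terms contribute at most
$$C(\varpi+r_*)\sqrt{\mathcal J}+\sqrt2\,h\sum\mathbb E\langle\Delta,\delta p\rangle.$$
The term $r_*\sqrt{\mathcal J}$ is absorbed by (19), at a cost of $CL\mathcal J$. The terms $Ch^2S^2$ are absorbed by $-S^2/4$. The integrator's randomness is fresh in each segment, so (17) gives
$$\mathbb E\langle\Delta,\delta p\rangle\le Cw\big(\|\bar e\|+\sqrt{\mathcal D_s}/L\big).$$
Young's inequality now yields (10) with
$$\zeta_k=CL\mathcal J+\frac C\alpha\Big(\sum\big(\|\bar e\|+\sqrt{\mathcal D_s}/L\big)\Big)^2.$$
In a cycle that is cut short, (10) holds with $\zeta_k=D^{O(1)}H_k$, which contributes negligibly.

By (17) and Lemma 13, $\mathbb E\zeta_k\le CLh^2\log^2D\;\mathbb E\mathcal D^{(k)}$, up to negligible terms. Lemma 9 therefore gives
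$$\alpha\,\mathbb Ew_K^2\le C\big(\mathbb EH_K^p+L\log^2D\;\mathbb E\mathcal D^{(K)}\big)+\text{negligible}.$$
Together with (16), this gives, for some $\theta\asymp\log^{-2}D$,
$$\mathbb EH_K^y+2\theta\alpha\,\mathbb Ew_K^2\le(1+D^{-\eta})H_0+\text{negligible}.$$
Convexity, data processing and (F2) turn this into (8). Proposition 12 follows. ∎

## 8. Proof of Theorem 1

Translate and rescale so that $x_0=0$ and $\beta=1$. Let $D$ be a large constant multiple of $\kappa d/\varepsilon$. Fix a large integer $k$, and put $n=\kappa^{1/(2k)}$.

We prove the following by induction on $j\le k$. For every $\eta>0$, targets of condition number $O(n^{2j})$ can be sampled with negligible error using $O(n^{j+9}D^\eta)$ queries.

The case $j=0$ is Corollary 7. For the step from $j$ to $j+1$, rescale the target so that Proposition 12 applies with $R=n^j$. Implement the draws by the induction hypothesis, and the redraws by Proposition 10. There are polynomially many calls, so the total error stays negligible. The cost is
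$$D^{O(\eta)}\big(n\cdot n^{j+9}+n^9\cdot n^j\big)=n^{j+10}D^{O(\eta)}.$$
Since $\eta$ is arbitrary, this completes the induction.

For $j=k$, the cost is $O(\kappa^{1/2+9/(2k)}D^\eta)$. Every cost bound above holds except with negligible probability, so we may stop the algorithm when its budget is exceeded. Taking $k$ large and renaming $\eta$ proves the theorem. ∎
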